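\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cor}{{\bf k}}
\newcommand{\shd}{\mathscr{D}}
\newcommand{\shf}{\mathscr{F}}
\newcommand{\shg}{\mathscr{G}}
\newcommand{\SSi}{\mathrm{SS}}
\newcommand{\rsect}{\mathrm{R}\Gamma}
\newcommand{\cl}{\colon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cupl}{cl}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\begin{document}

\title{Microlocal theory of sheaves and the Arnold conjecture for piecewise linear and subanalytic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
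\maketitle

\begin{abstract}
We prove Arnold's fixed point conjecture on the torus $\T^{2n}$, in its degenerate and non degenerate forms, for symplectic homeomorphisms which are piecewise linear, piecewise smooth or subanalytic. We also obtain the cup-length bound for Lagrangian intersections in cotangent bundles. No isotopy to the identity is assumed. The main tool is an involutivity theorem for the inverse image of a microsupport by such a homeomorphism.
\end{abstract}

\section*{Introduction}
In~\cite{CZ83}, C.~Conley and E.~Zehnder prove the conjecture of Arnold~\cite{Ar65} for the torus: a Hamiltonian diffeomorphism of $\T^{2n}$ has at least $2n+1$ fixed points, and at least $2^{2n}$ if they are non degenerate. For $n=1$ the first bound holds for homeomorphisms (see~\cite{Ma00}). For $n\geq2$ it does not: Buhovsky, Humili\`ere and Seyfaddini~\cite{BHS18} construct a Hamiltonian homeomorphism with a single fixed point.

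Our purpose is to decide the question for the singular maps which have a finite description, and first of all for the piecewise linear ones. Piecewise linear symplectic geometry is studied in~\cite{Gr98,BD24,Ro21}, and the introduction of~\cite{Ro21} explains how little of the smooth theory is available there. For $n\geq2$ we know of no published proof of the existence of even one fixed point. Note that a uniform approximation by Hamiltonian diffeomorphisms would give one fixed point and, in view of~\cite{BHS18}, no more.

\medskip
Let us state the results. We call a homeomorphism \emph{tame} if it is piecewise smooth or subanalytic, and \emph{symplectic} if it preserves the symplectic form where it is smooth. It need not be Lipschitz, as $(q,p)\mapsto(q,p+q^{1/3})$ shows.

The first result is the Arnold conjecture (Theorem~\ref{th:torus}). Let $\phi$ be a tame symplectic homeomorphism of $\T^{2n}$ which is homotopic to the identity and preserves the center of mass. Then $\phi$ has at least $2n+1$ fixed points, and at least $2^{2n}$ if they are non degenerate.

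The second result is its Lagrangian counterpart (Theorem~\ref{th:lag}). Let $M$ be a compact connected manifold and $\psi$ a tame exact symplectic homeomorphism of $T^*M$. Then the zero-section $0_M$ meets $\psi(0_M)$ in at least $\cupl(M)+1$ points, $\cupl(M)$ being the cup-length. For Hamiltonian diffeomorphisms this is due to Hofer and Laudenbach--Sikorav~\cite{Ho85,LS85}, and for general exact symplectic diffeomorphisms it follows from~\cite{Gu23}. In the singular case the ambient map has to enter the proof. Indeed, by~\cite{EM13}, a Darboux ball of dimension at least $6$ contains closed exact Lagrangians with one conical point.

\medskip
We follow Tamarkin's approach to non displaceability~\cite{Ta18}, in the form given by Guillermou and Schapira~\cite{GS14}. One adds a variable $t$ and moves a sheaf on $M\times\R$ by the quantization of an isotopy. A bound on the microsupport of the resulting family shows that the sheaf only changes by a torsion object.

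If $H$ is smooth, $K=H\circ\psi^{-1}$ is only continuous, but it still gives a family of sheaves, microsupported in the topological hypersurface $\{\sigma+K=0\}$. The problem is to show that this microsupport follows the flow of $H$ transported by $\psi$. A trajectory can only leave the microsupport on a singular stratum of $\psi$. We show that the microsupport would then lie in a $C^1$ manifold with boundary, and meet a boundary which is not co-isotropic. The involutivity theorem of~\cite{KS90} forbids this. Once these flows are quantized, we contract $T^*M$ onto $\psi(0_M)$ and pass to the limit. The variable $t$ ensures that each intersection point has a single action.

The closest earlier works are~\cite{BHS22} and~\cite{AI24}. They prove Arnold type statements for Hamiltonian homeomorphisms, in which spectral invariants are counted instead of points. We use the completeness theorem of~\cite{AI24,GV24}, and the Lusternik--Schnirelmann argument of Lemma~\ref{le:morse} is essentially that of~\cite{AI24}. The idea of applying involutivity to a limit of sheaves comes from Guillermou's proof of the Gromov--Eliashberg theorem~\cite{Gu23}. The idea of taking a limit under a conformal contraction comes from~\cite{AHV24}.

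\medskip
The paper is organized as follows.

Section~\ref{sec:tam} collects what we need on Tamarkin's category, and Section~\ref{sec:cont} attaches sheaves to continuous Hamiltonians.

Section~\ref{sec:tame} describes the local geometry of tame maps. Section~\ref{sec:inv} contains the main step, the involutivity theorem for these maps.

In Section~\ref{sec:quant} we quantize $\psi(0_M)$, and in Section~\ref{sec:arnold} we deduce the results above.

\medskip
Note that we treat neither closed symplectic manifolds other than tori, nor arbitrary bi-Lipschitz maps.

\section{Tamarkin's category and involutive sets}\label{sec:tam}
We fix a field $\cor$ and use the notations of~\cite{KS90}. Since we take limits, we work in unbounded derived categories. The microlocal Morse lemma remains valid there, as do the bounds for the microsupport of proper direct images, non characteristic inverse images, tensor products and direct sums (see~\cite{RS18} and~\cite[\S2]{AI24}).

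\subsubsection*{Contact notations}
For a manifold $X$ we set $J(X)=T^*X\times\R$, with coordinates $(q,p,t)$. We set $\lambda=p\,dq$, $\omega=d\lambda$ and $\alpha=dt-\lambda$. A function $f$ of class $C^1$ on $J(X)$ has a contact vector field
\[
V_f=\partial_pf\,\partial_q-(\partial_qf+p\,\partial_tf)\,\partial_p+(p\,\partial_pf-f)\,\partial_t ,
\]
and $V_f(f)=-f\,\partial_tf$. We write $(w,s,\sigma)$ for a point of $J(X\times\R)=J(X)\times T^*\R$. If $K(w,s)$ is of class $C^2$, the integral curves of $V_{\sigma+K}$ in $\{\sigma+K=0\}$ are the curves $(w(s),s,-K(w(s),s))$, where $w(s)$ is a trajectory of the time dependent field $V_K$.

\subsubsection*{The category $\shd(X)$}
Let $(q,t;\xi,\tau)$ be the coordinates on $T^*(X\times\R)$. We denote by $\shd(X)$ the category of the $F\in\mathsf{D}(\cor_{X\times\R})$ such that $F\star\cor_{\{t\geq0\}}\to F$ is an isomorphism, $\star$ being the convolution in $t$ (see~\cite{GS14}). Its objects are microsupported in $\{\tau\geq0\}$. We set
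\[
\Lambda(F)=\{(q,p,t)\in J(X);\ (q,t;-p,1)\in\SSi(F)\}.
\]
Thus $\Lambda(\cor_{\{t\geq g(q)\}})$ is the $1$-jet $j^1g$. For $X$ compact, we say that $F$ is \emph{strict} if $\SSi(F)\subset\{|\xi|\leq R\tau\}$ for some $R$.

Let $T_c$ be the translation by $c$ in $t$ and let $\tau_c\cl F\to T_cF$, $c\geq0$, be Tamarkin's morphism. We let $d(F,G)$ be the infimum of the $c$ for which there exist morphisms $F\to T_cG$ and $G\to T_cF$ whose two compositions are $\tau_{2c}$. This pseudo-distance is preserved by the changes of variables $t\mapsto t+g(q)$. It is not increased by convolution nor by inverse images in $X$.

\begin{proposition}[{\cite{AI24,GV24}}]\label{pr:limit}
Every Cauchy sequence in $\shd(X)$ has a limit. If $d(F_j,F)\to0$, then $\SSi(F)\subset\bigcap_i\overline{\bigcup_{j\geq i}\SSi(F_j)}$.
\end{proposition}

The second assertion holds because $F$ is the homotopy colimit of the $T_{-\epsilon}F$, $\epsilon\to0$, and hence of small translates of a subsequence of the $F_j$.

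\subsubsection*{Families}
We call \emph{family} an object $\shf\in\shd(X\times\R)$ such that, on $\SSi(\shf)$, the coefficient of $ds$ is bounded in absolute value by $\tau$ times a continuous function of $s$. The restriction $\shf_s\in\shd(X)$ is then non characteristic, so that
\begin{equation}\label{eq:slice}
\Lambda(\shf_s)\subset\{w;\ (w,s,\sigma)\in\Lambda(\shf)\text{ for some }\sigma\}.
\end{equation}
It is proved in~\cite{GS14} that the $\shf_s$ are isomorphic modulo torsion. We need the quantitative version.

\begin{proposition}[{\cite{AI20}, \cite[\S5]{AI24}}]\label{pr:torsion}
Let $\shf$ be a family and $c$ a continuous function such that $|\sigma|\leq c(s)$ on $\Lambda(\shf)$. Then $d(\shf_{s_1},\shf_{s_2})\leq2\int_{s_1}^{s_2}c(s)\,ds$ for $s_1\leq s_2$.
\end{proposition}

Let $K$ be a smooth function on $J(X)\times\R$, supported in $C\times\R$ with $C$ compact. Let $h_s$ be the flow of $V_K$, with $h_{s_0}=\id$. It lifts to a homogeneous Hamiltonian isotopy which is the identity near $\{\tau\leq0\}$. By~\cite{GKS12}, for any $F\in\shd(X)$ there is a family $\shf$ such that
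\begin{equation}\label{eq:gks}
\shf_{s_0}\simeq F,\qquad\Lambda(\shf)\subset\{(h_sw,s,-K(h_sw,s));\ w\in\Lambda(F),\ s\in\R\}.
\end{equation}

\subsubsection*{Involutive sets}
We denote by $C_w(Z)$ the tangent cone of a set $Z$ at $w$.

\begin{definition}
A locally closed subset $Z$ of $J(X)$ is \emph{involutive} if $\pm V_f(w)\in C_w(Z)$ for every $w\in Z$ and every $C^1$ function $f$ which vanishes on $Z$ near $w$.
\end{definition}

This property is local and invariant by smooth contact transformations. If $Z$ is involutive and $f$ is a $C^2$ function vanishing on $Z$, then $Z$ is locally invariant by the flow of $V_f$, by the theorem of Bony and Brezis~\cite{Bo69,Br70}.

The next lemma is a form of the involutivity theorem~\cite[Th.~6.5.4]{KS90}. We include a proof, in the spirit of~\cite{GV24}, which covers unbounded complexes.

\begin{lemma}\label{le:inv}
For $F\in\shd(X)$, the set $\Lambda(F)$ is involutive.
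\end{lemma}
\begin{proof}
Let $w$ and $f$ be as in the definition. Using a cut-off function, we assume that $f$ has compact support and vanishes on $\Lambda(F)$. Let $f_j$ be smooth functions, supported in a fixed compact set, which converge to $f$ in the $C^1$ topology. Let $h^j_s$ be their flows and $\shf^j$ the families~\eqref{eq:gks}, with $s_0=0$.

Since $V_{f_j}(f_j)=-f_j\partial_tf_j$, we have $|\sigma|\leq e^{c|s|}\sup_{\Lambda(F)}|f_j|$ on $\Lambda(\shf^j)$, with $c$ independent of $j$. Hence $d(\shf^j_{-r},F)\to0$ for each $r\in\R$. By Proposition~\ref{pr:limit} there are $w_j\in\Lambda(F)$ with $h^j_{-r}(w_j)\to w$ along a subsequence. Since $V_{f_j}\to V_f$ uniformly, a limit point of these $w_j$ is of the form $w+rV_f(w)+o(r)$, and it belongs to $\Lambda(F)$.
\end{proof}

\begin{lemma}\label{le:edge}
Let $N\subset T^*X$ be a $C^1$ submanifold with boundary, $F\in\shd(X)$ and $w=(y,t)\in\Lambda(F)$ with $y\in\partial N$. If $\Lambda(F)\subset N\times\R$ near $w$, then $T_y\partial N$ is co-isotropic.
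\end{lemma}
\begin{proof}
Write $N=\{f_1=\dots=f_r=0,\ g\geq0\}$ near $y$, with independent differentials. By Lemma~\ref{le:inv}, $\pm V_{f_i}(w)\in C_w(N\times\R)$. Hence all the brackets $\{f_i,f_j\}$ and $\{f_i,g\}$ vanish at $y$.
\end{proof}

\section{Continuous Hamiltonians}\label{sec:cont}

\begin{proposition}\label{pr:cont}
Let $K$ be a continuous function on $J(X)\times\R$, supported in $C\times[0,+\infty[$ with $C$ compact, and let $F\in\shd(X)$. There exists a family $\shf$ such that
\begin{enumerate}[{\rm(a)}]
\item over $\{s<-1\}$, $\shf$ is the inverse image of $F$,
\item $\Lambda(\shf)\subset\{\sigma+K=0\}$,
\item if $X$ is compact and $F$ is strict, the $\shf_s$ are strict, with a constant $R$ independent of $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Choose a compact set $C'$ and a smooth function $\chi\geq0$, supported in $C'\times[-1,+\infty[$ and equal to $1$ near $C\times[0,+\infty[$. Choose smooth functions $K_j$ supported in $\{\chi=1\}$ with $|K_j-K|\leq4^{-j}$. Then $K^j=K_j+3\cdot4^{-j}\chi$ decreases to $K$. We interpolate this sequence by a smooth family $K^a$, $a\in\R$, with $\partial_aK^a\leq0$.

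\medskip\noindent
(ii) Let $h^a_s$ be the flow of $K^a$ which is the identity for $s\leq-1$. We quantize it with the two parameters $(s,a)$ (see~\cite[Rem.~3.9]{GKS12}) and apply the kernel to $F$. We obtain $\shg\in\shd(X\times\R^2)$, whose restrictions $\shg^a$ are the families~\eqref{eq:gks} of the $K^a$.

On $\Lambda(\shg)$ the variable dual to $a$ is $p_a=\alpha(\partial_ah^a_s)$. It vanishes for $s\leq-1$ and satisfies $\partial_sp_a=-\partial_aK^a-p_a\partial_tK^a$ along the trajectories. Hence $p_a\geq0$, and the coefficient of $da$ is non positive on $\SSi(\shg)$. Let $\pi$ be the projection along $a$. As in~\cite[Prop.~4.8]{GKS12}, it follows that the left arrow in
\[
\shg^j\longleftarrow\mathrm{R}\pi_*(\shg_{\{j\leq a\leq j+1\}})\longrightarrow\shg^{j+1}
\]
is an isomorphism. Both arrows are isomorphisms over $\{s<-1\}$.

\medskip\noindent
(iii) Let $\shf$ be the homotopy colimit of the $\shg^j$. It satisfies~(a), and $\SSi(\shf)\subset\overline{\bigcup_{j\geq i}\SSi(\shg^j)}$ for each $i$. Therefore $\shf$ is a family and satisfies~(b). Since the flows are the identity outside $C'$, it also satisfies~(c).
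\end{proof}

We shall switch Hamiltonians on by means of the functions
\[
b(s)=\max(s,0)^4,\qquad\beta(s)=b'(s).
\]
They are semi-algebraic and $\beta$ is of class $C^2$.

\section{Tame symplectic maps}\label{sec:tame}
Let $\phi\cl P\to P'$ be a continuous injective map between symplectic manifolds of the same dimension. It is an open embedding. A \emph{cell} of $P$ is the image of a compact convex polytope of full dimension by a diffeomorphism defined near this polytope.

\begin{definition}
(a) The map $\phi$ is \emph{piecewise smooth} if $P$ is a locally finite union of cells, meeting along common faces, on each of which $\phi$ is the restriction of a $C^\infty$ map.

\noindent
(b) It is \emph{subanalytic} if $P$, $P'$ and their forms are real analytic and the graph of $\phi$ is subanalytic.

\noindent
(c) It is \emph{tame} if (a) or (b) holds. The set $P^\circ$ of points near which $\phi$ is $C^\infty$ is then dense. We say that $\phi$ is \emph{symplectic} if $\phi^*\omega'=\omega$ on $P^\circ$.
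\end{definition}

\subsubsection*{Primitives}
\begin{lemma}\label{le:prim}
Let $\Gamma$ be the graph of a tame symplectic map and $\eta$ a $1$-form near $\Gamma$ with $d\eta=\omega'-\omega$. Locally on $\Gamma$ there is a continuous function, unique up to a constant, which is a primitive of $\eta$ over $P^\circ$. If $P$ is compact, $\Gamma$ is a cycle made of finitely many polytopes parametrized by $C^1$ maps, and the primitives are $C^1$ in these parametrizations.
\end{lemma}
\begin{proof}
In case (a) the cells parametrize $\Gamma$. In case (b) we use the fact that a compact subanalytic set has a triangulation of class $C^1$ on each closed simplex~\cite{OS17}. The pull-back of $d\eta$ to a polytope of top dimension vanishes by density, so the pull-back of $\eta$ has a $C^1$ primitive. On a common face two primitives differ by a constant. Hence they can be glued on the star of a point, which is contractible. Two solutions differ by a continuous function which takes locally finitely many values, whence the uniqueness.
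\end{proof}

From now on $\phi\cl U\to T^*X$ is tame and symplectic, with $U$ open in $T^*X$ and $\dim X=n$. We say that $\phi$ is \emph{exact} if there is a continuous function $A$ on $U$ with $dA=\phi^*\lambda-\lambda$ on $U^\circ$. By Lemma~\ref{le:prim} this is the vanishing of a class in $H^1(U;\R)$. We then call
\[
\Phi(z,t)=(\phi(z),t+A(z))
\]
a \emph{lift} of $\phi$. It is an open embedding, and a smooth contact transformation over $U^\circ$.

\subsubsection*{Collars}
Let $S$ be a manifold and $e$ a continuous injective map from a neighborhood of $(x,0)$ in $S\times[0,+\infty[$ to a manifold. We say that $e$ is a \emph{collar at $x$} if it sends some neighborhood of $(x,0)$ onto a $C^1$ submanifold with boundary, the boundary being the image of $S\times\{0\}$.

\begin{lemma}\label{le:collar}
Let $e$ be subanalytic and $\dim S=k$. Then $e$ is a collar at all points of $S$ near $x$, outside a closed subanalytic set of dimension $<k$.
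\end{lemma}
\begin{proof}
We use the following theorem of Paw\l ucki~\cite{Pa85}. If two adjacent subanalytic strata $Y'$ and $Y$, of dimensions $k+1$ and $k$, satisfy Whitney's conditions, then $Y'\cup Y$ is locally a finite union of $C^1$ manifolds with common boundary $Y$.

Take a Whitney stratification of the image of a compact subanalytic neighborhood of $(x,0)$, compatible with $e(S\times\{0\})$. Remove the strata of dimension $<k$. The theorem applies at the remaining points of $e(S\times\{0\})$. Since $e$ is a topological embedding of a half-space, there is exactly one manifold in the union.
\end{proof}

Consider a cotangent chart of $U$. For a vector $v\in\R^{2n}$, let $\ell$ be the linear function whose Hamiltonian vector field is $v$. We have $\ell(z+rv)=\ell(z)$.

\begin{definition}
Let $S$ be a submanifold of $U$. A point $x\in S$ is \emph{admissible} if
\begin{enumerate}[{\rm(a)}]
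\item near $x$, $\phi|_S$ is a smooth embedding and $(\phi|_S)^*\omega=\omega|_S$,
\item in some cotangent chart there exists $v\notin T_xS$ such that the three maps
\[
e_\pm(z,r)=\bigl(\phi(z\pm rv),\ell(z)\bigr),\quad e_0(z,r)=\bigl(\phi(z+b(r)v),r,-\beta(r)\ell(z)\bigr)
\]
are collars at $x$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:adm}
{\rm(i)} If $\phi$ is piecewise smooth and $S$ is the interior of a face of positive codimension, all points of $S$ are admissible.

\noindent
{\rm(ii)} Let $\phi$ be subanalytic and let $\Sigma$ be a closed subanalytic subset, of dimension $k<2n$, of an open subset of $U$. There is a closed subanalytic subset $\Sigma'\subset\Sigma$ of dimension $<k$ such that $S=\Sigma\setminus\Sigma'$ is a submanifold and, near each point of $S$, the non admissible points lie in a closed subanalytic set of dimension $<k$.
\end{lemma}
\begin{proof}
(i) On each cell the differential of $\phi$ is symplectic, by continuity. Hence $\phi$ is there the restriction of a local diffeomorphism, and (a) holds. Choose $v$ tangent to none of the faces of codimension $1$ through $x$. Then $v$ points into the interior of a cell, and this cell contains $z+rv$ for $z\in S$ near $x$ and small $r\geq0$. The same holds for $-v$. So $e_\pm$ and $e_0$ are smooth immersions up to the boundary.

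\medskip\noindent
(ii) Take a Whitney stratification of the graph of $\phi$, compatible with the part above $\Sigma$, such that both projections have constant rank on the strata. Being injective, the projections are immersions on the strata. The strata of dimension $2n$ are Lagrangian and their union is dense, so all strata are isotropic by Whitney's condition. Let $\Sigma'\subset\Sigma$ be the projection of the strata of dimension $<k$ above $\Sigma$. Then (a) holds on $S$. For (b) we take any $v\notin T_xS$ and apply Lemma~\ref{le:collar}.
\end{proof}

\section{The involutivity theorem for tame maps}\label{sec:inv}
Let $\phi\cl U\to T^*X$ be tame, symplectic and exact, with lift $\Phi$. We also write $\Phi$ for its product with the identity of $T^*\R^m$, a map defined on an open subset of $J(X\times\R^m)$.

\begin{theorem}\label{th:inv}
For any $m\geq0$ and any $F\in\shd(X\times\R^m)$, the set $\Phi^{-1}\Lambda(F)$ is involutive.
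\end{theorem}

We say that $\phi$ is \emph{regular} on an open subset of $U$ if the conclusion holds above this subset, for all $m$ and all $F$. This is a local property. By Lemma~\ref{le:inv}, $\phi$ is regular on $U^\circ$.

\begin{proposition}\label{pr:remove}
Let $x$ be an admissible point of a submanifold $S$. Assume that $\phi$ is regular on the complement of $S$ in a neighborhood of $x$. Then $\phi$ is regular near $x$.
\end{proposition}
\begin{proof}
Let $F\in\shd(X\times\R^m)$ and $Z_0=\Phi^{-1}\Lambda(F)$. Since admissibility is an open condition on $S$, it is enough to prove that $Z_0$ is involutive near each point $w_0$ above $x$. We shall translate $Z_0$ away from $S$.

\medskip\noindent
(i) Let $v$ and $\ell$ be as in the definition. Choose a neighborhood $S_0$ of $x$ in $S$, all of whose points are admissible for this $v$, and $\delta>0$, such that $(z,r)\mapsto z-rv$ is an embedding of $S_0\times\mathopen]-\delta,\delta[$. Let $W$ be its image and $r\cl W\to\R$ the second coordinate. Let $\Omega$ be an open neighborhood of $x$ such that $S\cap\Omega$ is closed in $\Omega$ and contained in $S_0$, and $\phi$ is regular on $\Omega\setminus S$.

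We denote by $z(w)\in U$ the projection of a point $w$, and by $g_r$ the flow of $V_\ell$. Thus $z(g_rw)=z(w)+rv$. Let $H$ be a smooth function with compact support above $\Omega$, equal to $\ell$ on an open neighborhood $O_1$ of $w_0$ lying above $\Omega$. Choose an open neighborhood $O$ of $w_0$ and $\epsilon>0$ such that $b(\epsilon)<\delta$ and $g_r(O)\subset O_1$ for $0\leq r\leq b(\epsilon)$. Set $I=\mathopen]-\infty,\epsilon[$.

The function $K=\beta(s)\,H\circ\Phi^{-1}$, extended by zero, is continuous. Let $\shf$ be the family given by Proposition~\ref{pr:cont}. The map
\[
\theta(w,s)=\bigl(\Phi(g_{b(s)}w),\,s,\,-\beta(s)\ell(w)\bigr)
\]
is a homeomorphism from $O\times I$ onto an open subset of $\{\sigma+K=0\}$. The set $Z=\theta^{-1}\Lambda(\shf)$ is closed in $O\times I$. We denote by $Z(w)\subset I$ its fiber at $w$, and we claim that
\begin{equation}\label{eq:claim}
Z=(Z_0\cap O)\times I.
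\end{equation}

\medskip\noindent
(ii) For $s<0$ we have $\sigma=0$ on $\Lambda(\shf)$, so this set is invariant by $\partial_s$ there, by Lemma~\ref{le:inv}. Hence $Z(w)$ contains $\mathopen]-\infty,0[$ if $w\in Z_0$, and does not meet it otherwise. To prove~\eqref{eq:claim} it remains to see that no $Z(w)$ has a boundary point $s_1\geq0$ in $I$.

Assume that $s_1$ is such a point. Above $\Omega\setminus S$ the set $\Phi^{-1}\Lambda(\shf)$ is involutive. It is contained in $\{\sigma+\beta H=0\}$, hence locally invariant by $V_{\sigma+\beta H}$. Therefore $z(w)+b(s_1)v\in S$, that is,
\begin{equation}\label{eq:bdry}
z(w)\in W\quad\text{and}\quad b(s_1)=r(z(w)).
\end{equation}
In particular a fiber has at most one boundary point, and $Z(w)$ is contained in $\{s\geq s_1\}$ or in $\{s\leq s_1\}$. Pick $s_2\in I$ on the other side. Since $Z$ is closed, $s_2\notin Z(w')$ for $w'$ near $w$. For such $w'$, either $Z(w')$ is empty, or it has a boundary point $s_1(w')$. This point satisfies~\eqref{eq:bdry}, so it is close to $s_1$, and $Z(w')$ lies on the same side of it as $Z(w)$ does of $s_1$.

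\medskip\noindent
(iii) Assume that $s_1>0$. By (ii), for $(w',s)\in Z$ near $(w,s_1)$, the point $z(w')+b(s)v$ is of the form $z\pm\rho v$, with $z\in S_0$, $\rho\geq0$ small and a fixed sign. Hence, near $\theta(w,s_1)$, the set $\Lambda(\shf)$ lies above
\[
N=\{(y,s,\sigma);\ (y,-\sigma/\beta(s))\in\operatorname{im}e_\pm\}\times T^*\R^m.
\]
This is a $C^1$ manifold with boundary, and $\theta(w,s_1)$ is a point of $\Lambda(\shf)$ above $\partial N$. Now $\phi|_S\times\id$ maps
\[
Y=\{(z,s,\sigma);\ z\in S,\ \sigma+\beta(s)\ell(z)=0\}\times T^*\R^m
\]
diffeomorphically onto $\partial N$ and preserves the induced $2$-forms. The Hamiltonian vector field of $\sigma+\beta\ell$ is not tangent to $Y$, because $\beta(s_1)v$ is not tangent to $S$. So $Y$ is not co-isotropic. Since co-isotropy only depends on the dimension and on the rank of the induced form, neither is $\partial N$. This contradicts Lemma~\ref{le:edge}.

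\medskip\noindent
(iv) Assume that $s_1=0$. By (iii) all the boundary points $s_1(w')$ are $0$. Hence $z(w')\in S_0$ for $(w',s)\in Z$ near $(w,0)$, and $s$ has a fixed sign. Near $\theta(w,0)$, the set $\Lambda(\shf)$ thus lies above $N=\{s\leq0,\ \sigma=0\}$ or above $N=\operatorname{im}e_0\times T^*\R^m$. In both cases $\partial N$ is contained in $\{s=\sigma=0\}$, so it is not co-isotropic. This again contradicts Lemma~\ref{le:edge}, and~\eqref{eq:claim} is proved.

\medskip\noindent
(v) Choose $s_3\in\mathopen]0,\epsilon[$. For $s>0$ the map
\[
(w,s,\sigma)\mapsto(g_{b(s)}w,\,s,\,\sigma-\beta(s)\ell(w))
\]
is a smooth contact transformation. By~\eqref{eq:claim} it sends the germ of $Z_0\times\{\sigma=0\}$ at $(w_0,s_3,0)$ onto the germ of $\Phi^{-1}\Lambda(\shf)$ at a point above $x+b(s_3)v\in\Omega\setminus S$. The latter germ is involutive, hence so is the former. Testing this on functions of $w$ alone, we find that $Z_0$ is involutive near $w_0$.
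\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:inv}]
Let $B$ be the closed set of points near which $\phi$ is not regular.

\medskip\noindent
(i) Assume that $\phi$ is piecewise smooth and $B\neq\emptyset$. Among the interiors of faces which meet $B$, let $S$ be one of maximal dimension, and let $x\in S\cap B$. Then $S$ has positive codimension and $B\subset S$ near $x$. Lemma~\ref{le:adm} and Proposition~\ref{pr:remove} give $x\notin B$, a contradiction.

\medskip\noindent
(ii) Assume that $\phi$ is subanalytic. We prove the following by induction on $k<2n$: if, in some open set, $B$ is contained in a closed subanalytic set $\Sigma$ of dimension $\leq k$, then $B$ does not meet this open set. The case $k=-1$ is trivial.

Take $\Sigma'$ and $S$ as in Lemma~\ref{le:adm}. By Proposition~\ref{pr:remove}, $B$ contains no admissible point of $S$. The induction hypothesis, applied near each point of $S$, gives $B\cap S=\emptyset$. Then $B\subset\Sigma'$, and we apply it once more. The case $k=2n-1$ gives $B=\emptyset$.
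\end{proof}

\section{Quantization}\label{sec:quant}
Let $M$ be a compact connected manifold and $\psi$ a tame exact symplectic homeomorphism of $T^*M$, with lift $\Psi$.

\begin{proposition}\label{pr:flow}
Let $H$ be a smooth function on $J(M)$ with compact support and let $h_r$ be the flow of $V_H$. Let $F\in\shd(M)$ and let $\shf$ be the family given by Proposition~\ref{pr:cont} for $K=\beta(s)\,H\circ\Psi^{-1}$. Then
\[
\Lambda(\shf)=\bigl\{\bigl(\Psi(h_{b(s)}w),\,s,\,-\beta(s)H(h_{b(s)}w)\bigr);\ w\in\Psi^{-1}\Lambda(F),\ s\in\R\bigr\}.
\]
\end{proposition}
\begin{proof}
The closed set $\Psi^{-1}\Lambda(\shf)$ is contained in $\{\sigma+\beta H=0\}$ and is involutive by Theorem~\ref{th:inv}. It is therefore a union of integral curves of $V_{\sigma+\beta H}$. For $s<-1$ it equals $\Psi^{-1}\Lambda(F)\times\{\sigma=0\}$.
\end{proof}

We set $F_0=\cor_{\{t\geq0\}}\in\shd(M)$ and $\Lambda_0=\Lambda(F_0)=0_M\times\{0\}$.

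\begin{theorem}\label{th:quant}
There exists a strict object $F\in\shd(M)$ such that $\Lambda(F)\subset\Psi(\Lambda_0)$ and $d(F,F_0)<\infty$.
\end{theorem}
\begin{proof}
Choose $c$ such that $\Psi^{-1}(\Lambda_0)\subset\{|p|\leq c,\ |t|\leq c\}$, and choose $H$ equal to $t$ near this last set. On it we have $h_r(q,p,t)=(q,e^{-r}p,e^{-r}t)$ for $r\geq0$. We apply Proposition~\ref{pr:flow} to $F_0$. On $\Lambda(\shf)$ we have $|\sigma|\leq c\,\beta(s)e^{-b(s)}$, and the integral of this function over $\R$ is $c$.

By Proposition~\ref{pr:torsion} the sequence $\shf_j$, $j\to+\infty$, is Cauchy, and its limit $F$ satisfies $d(F,F_0)\leq2c$. By~\eqref{eq:slice}, $\Lambda(\shf_j)$ is contained in $\Psi h_{b(j)}\Psi^{-1}(\Lambda_0)$, and these sets accumulate only on $\Psi(\Lambda_0)$. We conclude by Propositions~\ref{pr:limit} and~\ref{pr:cont}~(c).
\end{proof}

\section{The Arnold conjecture}\label{sec:arnold}
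\subsubsection*{Lagrangian intersections}
For a complex of sheaves $G$, a smooth function $\rho$ and a point $y$, we set
\[
\mu_y(G,\rho)=H^*\bigl(\rsect_{\{\rho\geq\rho(y)\}}G\bigr)_y.
\]
This group vanishes unless $d\rho(y)\in\SSi(G)$, in which case we call $y$ \emph{critical}. Assume that $\rho$ is proper and bounded below on the support of $G$. Assume also that the critical points in $\{c_1\leq\rho<c_2\}$ are finite in number and lie on one level. The microlocal Morse lemma then gives a long exact sequence
\begin{equation}\label{eq:morse}
\cdots\to\bigoplus_y\mu_y(G,\rho)\to H^*(\{\rho<c_2\};G)\to H^*(\{\rho<c_1\};G)\to\cdots .
\end{equation}
We let $\cupl(M)$ be the largest number of classes of positive degree in $H^*(M;\cor)$ whose product is not zero.

\begin{lemma}\label{le:morse}
Let $F\in\shd(M)$ be strict, with $\Lambda(F)$ compact and $d(F,F_0)<\infty$. Then $F$ vanishes for $t\ll0$. If the function $t$ has only finitely many critical points $y_1,\dots,y_r$, then
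\[
r\geq\cupl(M)+1\quad\text{and}\quad\sum_i\dim\mu_{y_i}(F,t)\geq\dim H^*(M;\cor).
\]
\end{lemma}
\begin{proof}
Let $c>d(F,F_0)$. For $t\ll0$, $F$ is locally constant, so $\tau_{2c}$ is an isomorphism there. Since it factors through $T_cF_0$, $F$ vanishes for $t\ll0$.

The spaces $E(a)=H^*(\{t<a\};F)$ are modules over $H^*(M;\cor)$, and the morphisms $\tau$ induce the restriction maps between them. They vanish for $a\ll0$ and are independent of $a$ for $a\gg0$. Comparing with $F_0$, we get $E(a)\simeq H^*(M;\cor)$ as modules for $a\gg0$. The second inequality follows from~\eqref{eq:morse}.

The first term of~\eqref{eq:morse} is the cohomology of a complex with finite support on $M$, so classes of positive degree act on it by zero. There are at most $r$ critical levels. Hence any product of $r$ such classes annihilates $H^*(M;\cor)$.
\end{proof}

\begin{theorem}\label{th:lag}
Let $M$ be a compact connected manifold and $\psi$ a tame exact symplectic homeomorphism of $T^*M$. Then $\psi(0_M)\cap0_M$ has at least $\cupl(M)+1$ points.
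\end{theorem}
\begin{proof}
Take $F$ as in Theorem~\ref{th:quant}. The projection $\Psi(\Lambda_0)\to\psi(0_M)$ is bijective, so the critical points of $t$ inject into $\psi(0_M)\cap0_M$. If this set is finite we apply Lemma~\ref{le:morse}.
\end{proof}

\subsubsection*{Fixed points on the torus}
Let $M=\T^{2n}=\R^{2n}/\Z^{2n}$, with a constant symplectic form $\omega$. We consider a tame symplectic homeomorphism $\phi$ of $M$ which is homotopic to the identity and preserves the center of mass. This means that
\begin{equation}\label{eq:hyp}
\phi\text{ has a lift }x\mapsto x+u(x),\text{ with $u$ periodic and }\int_Mu\,\omega^n=0.
\end{equation}
A fixed point is \emph{non degenerate} if $\phi$ is smooth near it and $1$ is not an eigenvalue of $d\phi$.

We identify $(\R^{2n}\times\R^{2n})/\Z^{2n}$, with coordinates $(x,y)$, to $T^*M$ by $q=(x+y)/2$ and $p=\omega(y-x,\cdot)$. Then $d\lambda=\omega_y-\omega_x$, and
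\[
\psi(x,y)=(x,y+u(y))
\]
is a tame symplectic homeomorphism of $T^*M$. Its lift to $T^*\R^{2n}$ is at bounded distance from the identity. The points of $L\cap0_M$, where $L=\psi(0_M)$, are the zeros of $u$.

\begin{lemma}\label{le:exact}
The map $\psi$ is exact.
\end{lemma}
\begin{proof}
For $1\leq j\leq 2n$ consider the smooth form
\[
\eta_j=(y_j-x_j)\,\omega_y^n-dx_j\wedge\lambda\wedge\sum_{i=0}^{n-1}\omega_y^i\wedge\omega_x^{n-1-i}.
\]
The two forms of which it is the difference both have differential $-dx_j\wedge(\omega_y^n-\omega_x^n)$. So $\eta_j$ is closed, and it is exact because it vanishes on $0_M$. By Lemma~\ref{le:prim} we may use the Stokes formula on $L$, where $\omega_x=\omega_y$. We get
\[
n\int_Ldx_j\wedge\lambda\wedge\omega_x^{n-1}=\int_Mu_j\,\omega^n=0.
\]
The local primitives of $\lambda$ on $L$ define a class in $H^1(L;\R)\simeq H^1(M;\R)$. The pairing given by $\omega^{n-1}$ on this space is non degenerate, so the class is zero.

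Thus $\omega(u,dx+\frac12du)=dA_0$ on $M^\circ$, for a continuous function $A_0$ on $M$. A direct computation shows that $A_0(y)+\frac12\omega(y-x,u(y))$ is a primitive of $\psi^*\lambda-\lambda$.
\end{proof}

We shall need to conjugate $\psi$ by a shear $(q,p)\mapsto(q+\epsilon p,p)$. A shear is exact and fixes $0_M$ pointwise, so this preserves all the properties above. In the next lemma $\psi$ is any such conjugate, $\Psi$ is a lift, and $F$ is given by Theorem~\ref{th:quant}.

Let $f$ be a smooth function on $M$. We say that a point $w=(q,p,t)$ of $\Psi(j^1f)$ is \emph{plain} if the following conditions hold:
\begin{enumerate}[{\rm(a)}]
\item $\Psi$ is smooth near $\Psi^{-1}(w)$,
\item near $w$, $\Psi(j^1f)$ is the $1$-jet of a smooth function $g$,
\item no other point of $\Psi(j^1f)$ projects to $(q,t)$.
\end{enumerate}
Let $w$ be a plain point of $\Psi(\Lambda_0)$. Near $(q,t)$, $\SSi(F)$ is contained in the union of the zero-section and the positive conormal of $\{t=g\}$. Hence $F$ is there the inverse image by $t-g$ of a complex on an interval, and we have a distinguished triangle
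\begin{equation}\label{eq:local}
B_{M\times\R}\to F\to E_{\{t<g\}}\xrightarrow{+1}
\end{equation}
near $(q,t)$, where $B$ and $E$ are graded vector spaces.

\begin{lemma}\label{le:simple}
At any plain point of $\Psi(\Lambda_0)$ we have $\dim E=1$.
\end{lemma}
\begin{proof}
We write the point as $w=\Psi(x,0,0)=(q_0,p_0,t_0)$. We shall pair $F$ with a second sheaf which sees only $w$ over a long interval of actions.

\medskip\noindent
(i) Let $\iota(q,p,t)=(q,-p,-t)$. Then $\Psi^\iota=\iota\Psi\iota$ is also the lift of a tame exact symplectic homeomorphism. Let $F^\iota$ be the object given by Theorem~\ref{th:quant} for it. Choose $c$ larger than $d(F,F_0)$, $d(F^\iota,F_0)$ and the distance from the lift of $\psi$ to the identity. These bounds persist when we pull everything back to a cover $\R^{2n}/(l\Z)^{2n}$, which we still denote by $M$.

Set $T=20c$. For $l$ large there is a smooth function $f\geq0$ on $M$ with $|df|<1$, which has a non degenerate minimum $f(x)=0$ and no other critical point in $\{f\leq T\}$. We take its Hessian at $x$ so small that $\Psi(j^1(-f))$ is a $1$-jet near $w$.

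We may also assume that $w$ is a plain point of $\Psi(j^1(-f))$. Indeed, $x$ is isolated in the set $Y$ of the $x'$ such that $\psi(x',-df(x'))\in T^*_{q_0}M$. The closed set $\psi^{-1}(T^*_{q_0}M)$ is subanalytic of dimension $\dim M$, or is a locally finite union of compact subsets of submanifolds of this dimension. By transversality, a small perturbation of $f$ away from $x$ makes $Y$ finite. We then add to $f$ a $C^1$-small function, locally constant near $Y$ and zero near $x$. This does not change $Y$, and it moves the other points above $q_0$ off the level $t_0$.

\medskip\noindent
(ii) We apply Proposition~\ref{pr:flow} to $\Psi^\iota$, $F^\iota$ and a function $H$ equal to $-f(q)$ on a large compact set. We have $h_r(\Lambda_0)=j^1(rf)$ for $0\leq r\leq1$. Hence $F'=\shf_1$ is strict and
\[
\Lambda(F')\subset\iota\Psi(j^1(-f)).
\]
After the change of variables $t\mapsto t-b(s)f(q)$, the points of $\Lambda(\shf)$ with $s\leq1$ satisfy $\sigma=\beta(s)(f(x')-f(q))$, for some $x'$ at distance at most $c$ from $q$. Thus $|\sigma|\leq c\beta(s)$, and Proposition~\ref{pr:torsion} gives $d(F',\cor_{\{t\geq f\}})<3c$. It follows that
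\begin{equation}\label{eq:dist}
d(F\star F',\cor_{\{t\geq f\}})<4c.
\end{equation}

\medskip\noindent
(iii) Let $G$ be the tensor product of the inverse images of $F$ and $F'$ on $M\times\R^2$, and let $\rho=t_1+t_2$. By Lemma~\ref{le:morse}, $\rho$ is proper and bounded below on the support of $G$. Since $F$ and $F'$ are strict, $\SSi(G)$ is bounded by the sum of their microsupports.

At a critical point $(q,t_1,t_2)$ there is therefore some $p$ with $(q,p,t_1)\in\Psi(\Lambda_0)$ and $(q,p,-t_2)\in\Psi(j^1(-f))$. Since $\psi$ is injective, $(q,p)=\psi(x',0)$ with $df(x')=0$, and $t_1+t_2=f(x')$. So the only possible critical point in $\{\rho\leq T\}$ is $y=(q_0,t_0,-t_0)$, and~\eqref{eq:morse} gives
\[
H^*(\{t<a\};F\star F')\simeq\mu_y(G,\rho)\quad\text{for }0<a\leq T,
\]
compatibly with restrictions. The corresponding spaces for $\cor_{\{t\geq f\}}$ are $H^*(\{f<a\};\cor)\simeq\cor$. By~\eqref{eq:dist} and the choice of $T$, we obtain $\dim\mu_y(G,\rho)=1$.

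\medskip\noindent
(iv) By (i), $F'$ has near $(q_0,-t_0)$ a triangle of the form~\eqref{eq:local}, with data $B'$, $E'$, $g'$. The function $g+g'$ has a non degenerate critical point at $q_0$, because $0_M$ and the graph of $-df$ are transversal at $x$. A tensor product with a constant factor does not have $d\rho$ in its microsupport, so it does not contribute to $\mu_y$. Hence, up to a shift,
\[
\mu_y(G,\rho)\simeq E\otimes E'\otimes\mu_y(\cor_{\{t_1\geq g,\ t_2\geq g'\}},\rho).
\]
The last factor has dimension $1$ by the classical Morse lemma, since $\rho=(g+g')+(t_1-g)+(t_2-g')$. Therefore $\dim E=1$.
\end{proof}

\begin{theorem}\label{th:torus}
Let $\phi$ be a symplectic homeomorphism of $\T^{2n}$ which is piecewise smooth (for example piecewise linear) or subanalytic, and which satisfies~\eqref{eq:hyp}. Then $\phi$ has at least $2n+1$ fixed points. If all its fixed points are non degenerate, it has at least $2^{2n}$.
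\end{theorem}
\begin{proof}
(i) The first assertion follows from Lemma~\ref{le:exact} and Theorem~\ref{th:lag}, since $\cupl(\T^{2n})=2n$.

\medskip\noindent
(ii) In the non degenerate case $L\cap0_M$ consists of a finite number $r$ of points, at which $L$ is smooth and transversal to $0_M$. After conjugating $\psi$ by a generic shear, $L$ is also transversal to the fibers there. Near each of the corresponding points, $\Psi(\Lambda_0)$ is the $1$-jet of a function $g$.

We claim that $j^1g(q)$ is plain for almost every $q$. The part of $L$ which comes from $M\setminus M^\circ$ is covered by finitely many smooth images of manifolds of dimension $<2n$, so its projection to $M$ is a null set. So is the set of critical values of the projection on the rest of $L$. Above the other points, $\Psi(\Lambda_0)$ is covered by countably many local $1$-jets $j^1g'$. Each set $\{g=g',\ dg\neq dg'\}$ is a hypersurface, and the claim follows.

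\medskip\noindent
(iii) We can thus choose a $C^2$-small function $\chi$ on $M$, affine near each of the $r$ points, such that the graph of $d\chi$ meets $L$ transversally in exactly $r$ points, all of which lift to plain points. By~\eqref{eq:local}, Lemma~\ref{le:simple} and the classical Morse lemma, $\mu(F,t-\chi)$ has dimension $1$ at each of them. We apply Lemma~\ref{le:morse} to the image of $F$ by $t\mapsto t-\chi(q)$ and obtain $r\geq\dim H^*(\T^{2n};\cor)=2^{2n}$.
\end{proof}

\end{document}
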